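\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}

\title{Unique solvability of the global Riemann--Hilbert problem in two-dimensional inverse scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lakshtanov, Novikov and Vainberg reduced fixed-energy inverse scattering in the plane to a Riemann--Hilbert problem that tolerates Faddeev exceptional points. They solved it for generic bounded potentials at generic points. We prove that it is uniquely solvable for every compactly supported complex potential in $L^p$, $p>1$, at every point. At almost every point the same holds for every compactly supported distribution that defines a Schr\"odinger operator through a closable sectorial form. Consequently, boundary data determine every potential in $L\log L$, and every real potential in $L^1$ for which the operator is bounded below. A counterexample shows that $L\log L$ cannot be replaced by $L\log^\alpha L$ with $\alpha<1$, and that the lower bound cannot be dropped.
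\end{abstract}

\section{Introduction}

We study the equation
\begin{equation}\label{schr}
-\Delta\psi+v\psi=E\psi,\qquad x\in\R^2,
\end{equation}
at one energy $E>0$, for potentials in the following class $\cV$:
\begin{equation}\label{class}
\begin{array}{c}
v\text{ is a compactly supported complex distribution, and the form}\\
\int|\nabla u|^2dx+\langle v,|u|^2\rangle\text{ on }C_c^\infty(\R^2)\text{ is sectorial and closable in }L^2.
\end{array}
\end{equation}
This is the condition under which $-\Delta+v$ is defined by the Friedrichs method. Among compactly supported potentials it is satisfied by those in $L^p$, $p>1$, by those in $L\log L$, and by measures of the Kato class. It is also satisfied by every real $v\in L^1+H^{-1}$ whose form is bounded below; see subsection \ref{s21}.

We are concerned with two inverse problems.

\begin{problem}\label{p1}
Recover $v$ from its scattering amplitude at the energy $E$.
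\end{problem}

\begin{problem}\label{p2}
Recover $v$ from the Cauchy data of the solutions of \eqref{schr} on the boundary of a domain that contains its support.
\end{problem}

The Riemann--Hilbert and $\bar\partial$ approach to these problems was developed in \cite{GM,N92}. It uses Faddeev's exponentially growing solutions, which fail to exist at the exceptional points of the spectral parameter. Lakshtanov, Novikov and Vainberg \cite{LNV} enclosed all exceptional points in an annulus and obtained a nonlocal Riemann--Hilbert problem with regular data. For real bounded $v$ they reduced it to a Fredholm equation. They proved that the equation for the potential $sv$ is uniquely solvable for almost every $s$ and almost every $x$ \cite[Proposition 4.2]{LNV}. Lakshtanov and Vainberg \cite{LV} treated real potentials in $L^p$, $p>1$. Their equation is solved near a given point for a generic set of potentials, which may depend on the point. Neither paper decides solvability for a given large potential.

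Uniqueness in problem \ref{p2} has been studied by other means. Nachman \cite{Na} proved it for potentials of conductivity type. Nachman, Regev and Tataru \cite{NRT} extended his method to conductivities whose logarithm lies in $\dot H^1$; in both works the operator is positive. Without positivity, uniqueness was proved by Bukhgeim \cite{B} for regular potentials and by Bl\aa sten, Tzou and Wang \cite{BTW} for $L^p$, $p>4/3$. The best results known to us are those of C\^arstea and Wang \cite{CW} and of Feizmohammadi \cite{F}, who independently proved uniqueness for complex potentials in $L^p$, $p>1$. The first uses quadratic phases. The second combines the $\bar\partial$-equation at large frequencies with a Carleman estimate.

In the present work we obtain the following.
\begin{itemize}
\item For \emph{every} $v\in\cV$ the Riemann--Hilbert problem of \cite{LNV} has exactly one solution at almost every $x$, and this solution gives $v$ (theorem \ref{main}).
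\item For every $v\in L^p$, $p>1$, this holds at \emph{every} $x$. The problem is then equivalent to a uniquely solvable Fredholm equation of the second kind (theorem \ref{fred}).
\item Problem \ref{p2} has at most one solution in $\cV$, and so does problem \ref{p1} whenever the scattering solutions are defined (theorem \ref{uniq}).
\item Uniqueness fails for a potential $v\le0$ that belongs to $L\log^\alpha L$ for all $\alpha<1$ and satisfies $sv\in\cV$ for all $0\le s<1$ (theorem \ref{cloak}).
\end{itemize}

The main step is a vanishing lemma. We multiply a solution of the Riemann--Hilbert problem at the point $x$ by the Faddeev solution at a variable point $y$, and obtain an exact differential form in the spectral parameter. Its integral to infinity solves \eqref{schr} for $y\ne x$. For the normalized solution this integral is a Green function with a logarithmic pole at $x$. For a solution of the homogeneous problem there is no pole, and the integral must vanish.

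Pairing eigenfunctions with dual eigenfunctions in this way is familiar in soliton theory; compare the Cauchy--Baker--Akhiezer kernel of Grinevich and Orlov, as presented in \cite{GS}. Our estimates for Faddeev solutions adapt the spaces and the averaging of Haberman and Tataru \cite{HT}, together with the Riccati representation of semibounded forms in \cite{JMV}. The counterexample uses concentrated, almost resonant wells, as does the counterexample to unique continuation of Kenig and Nadirashvili \cite{KN}. For cloaking by non-integrable potentials see \cite{GLU}.

\section{Preliminary results on direct scattering}\label{s2}

The lemmas of this section are proved in section \ref{s6}. Pairings are bilinear, $\|\cdot\|_p$ is the norm of $L^p(\R^2)$, and the Fourier transform is unitary. Constants may depend on $v$, on $E$ and on the radius $R$ introduced below.

\subsection{The energy space}\label{s21}

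Put $Q(u,w)=\int\nabla u\cdot\nabla w\,dx+\langle v,uw\rangle$. Sectoriality means that, for some $c_0$, $C$ and all $u\in C_c^\infty$,
\[
\|u\|_\cH^2:=\Re Q(u,\bar u)+c_0\|u\|_2^2\ge\|u\|_2^2,\qquad |\Im Q(u,\bar u)|\le C\|u\|_\cH^2 .
\]
Closability means that the completion $\cH$ of $C_c^\infty$ in this norm embeds in $L^2$. Then $Q$ is bounded on $\cH$, and $L^2$ is dense in $\cH^*$. Conjugation is an isometry of $\cH$. Since $v$ has finite order, $H^s\subset\cH$ for large $s$.

If $|\langle v,|u|^2\rangle|\le s\|\nabla u\|_2^2+C\|u\|_2^2$ with $s<1$, then $v\in\cV$ and $\cH=H^1$. This inequality holds with every $s>0$ for Kato measures. It also holds with every $s>0$ for $v\in L\log L$, by Trudinger's inequality and the density of bounded functions in $L\log L$.

\begin{lemma}\label{Lform}
{\rm(a)} If $v\in L^1+H^{-1}$ has compact support and its form is sectorial, then $v\in\cV$.

{\rm(b)} Let $v\in\cV$. Then $\cH\subset H^{1/2}\subset L^4$. For $u\in\cH$, $T>0$ and smooth $f$ with $f,\nabla f\in L^\infty$,
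\begin{gather}
\|fu\|_\cH\le\|f\|_\infty\|u\|_\cH+\|u\nabla f\|_2,\label{prod}\\
\||\xi|^{1/2}\hat u\|_2\le CT^{-1/2}\|u\|_\cH\quad\text{if }\hat u(\xi)=0\text{ for }|\xi|<T.\label{high}
\end{gather}
\end{lemma}

Fix $\chi\in C_c^\infty$ equal to $1$ near $\supp v$. Since $\langle v,u\rangle=Q(\chi,u)+\int u\Delta\chi$, we have $v\in\cH^*$. We write $u\in\cH_\loc(\Omega)$ if $\varphi u\in\cH$ for all $\varphi\in C_c^\infty(\Omega)$, and $\cH_\loc=\cH_\loc(\R^2)$. For such $u$ the product $vu$ is the distribution $\varphi\mapsto\langle v,\varphi u\rangle$. A \emph{solution} in $\Omega$ is a function in $\cH_\loc(\Omega)$ that satisfies \eqref{schr} in the sense of distributions.

\begin{lemma}\label{Lsol}
{\rm(a)} A limit in $L^2_\loc(\Omega)$ of solutions in $\Omega$ is a solution in $\Omega$.

{\rm(b)} If $u$ is a solution in $\R^2\setminus\{x\}$ and $\|u\|_{L^2(B(x,r))}\le Cr$ for $0<r\le1$, then $u$ is a solution in $\R^2$.
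\end{lemma}

\subsection{Free Green functions}

For $\lambda\in\C\setminus0$ and $z=x_1+ix_2$ define $k=k(\lambda)\in\C^2$, $k^2=E$, by
\[
e_\lambda(x):=e^{ikx}=\exp\Big(\frac{i\sqrt E}{2}\big(\lambda\bar z+z/\lambda\big)\Big).
\]
Write $k=a+i\eta$, $N=|a|$ and $\lambda^*=-1/\bar\lambda$. Identifying $\R^2$ with $\C$, we have
\[
a=\frac{\sqrt E}{2}\big(\lambda+1/\bar\lambda\big),\qquad \eta=\frac{\sqrt E}{2i}\big(\lambda-1/\bar\lambda\big).
\]
The map $\lambda\mapsto-\lambda$ changes the sign of $k$. The map $\lambda\mapsto\lambda^*$ changes the sign of $a$ and preserves $\eta$.

Let $G^+=-\frac i4H_0^{(1)}(\sqrt E|x|)$ be the outgoing Green function. For $|\lambda|\neq1$ the Faddeev Green function is
\[
G_\lambda=e_\lambda g,\qquad g(x)=-\frac1{(2\pi)^2}\int\frac{e^{i\xi x}}{S(\xi)}\,d\xi,\qquad S(\xi)=\xi^2+2k\xi .
\]
For $|\lambda|>1$ let $\gamma_\lambda$ be the logarithmic spiral from $\lambda^*$ to $\lambda$ along which the argument increases by $\pi$. Put $\gamma_{\lambda^*}=\gamma_\lambda$. Then
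\begin{equation}\label{green}
G_\lambda=G_{\lambda^*}=G^++\frac1{4\pi}\int_{\gamma_\lambda}e_\varsigma\,\frac{d\varsigma}{\varsigma}.
\end{equation}
This is the integrated form of the formulas in \cite[section 3]{N92} and \cite[section 6]{LNV}. It follows from the residue theorem on shifting the contour in the Fourier integral for $G^+$ by $i\eta$.

\subsection{Faddeev functions}

A point $\lambda$, $|\lambda|\ne1$, is \emph{exceptional} if $u=G_\lambda*(vu)$ has a nonzero solution in $\cH_\loc$. For $R>1$ put
\[
\Lambda=\{R^{-1}<|\lambda|<R\},\qquad U=(\C\setminus0)\setminus\Lambda .
\]
We call $R$ \emph{admissible} if $U$ contains no exceptional points. All the annuli allowed in \cite{LNV} are admissible. We also use the notation
\[
[\lambda]=\max(|\lambda|,|\lambda|^{-1}),\quad U_n=\{\lambda\in U:2^n\le[\lambda]<2^{n+1}\},\quad d\sigma=\frac{d\Re\lambda\,d\Im\lambda}{|\lambda|^2}.
\]

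\begin{lemma}\label{Ldir}
Let $v\in\cV$. Every sufficiently large $R$ is admissible. If $R$ is admissible, the following statements hold for $\lambda\in U$.

{\rm(a)} For $f\in C^\infty(\R^2)$ and compactly supported $F\in\cH^*$, the equation
\begin{equation}\label{LS}
u=f+G_\lambda*(F+vu)
\end{equation}
has a unique solution $u=P_\lambda f+\cG_\lambda F\in\cH_\loc$. It is continuous in $f$ and real-analytic in $\lambda$. Moreover, $\langle F',\cG_\lambda F\rangle=\langle F,\cG_{-\lambda}F'\rangle$.

{\rm(b)} If $u$ is a solution in $\R^2$ and $e_{-\lambda}u\in L^4$, then $u=0$.

{\rm(c)} Put $\psi(\lambda)=\psi(\cdot,\lambda)=P_\lambda e_\lambda=e_\lambda\mu$ and $m=\mu-1$. Then $m(\cdot,\lambda)\in L^4$ and
\begin{gather}
\int_{U_n}\|m(\cdot,\lambda)\|_4^2\,d\sigma\le C2^{-n},\label{mean}\\
v=\lim_{n\to\infty}\frac1{\sigma(U_n)}\int_{U_n}(\Delta_x+2ik\cdot\nabla_x)\mu\,d\sigma\quad\text{in }\mathcal D'(\R^2).\label{rec}
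\end{gather}

{\rm(d)} Suppose that $u=G^+*(vu)$ has only the zero solution in $\cH_\loc$; this is always so for real $v$. Then $u=f+G^+*(vu)$ has a unique solution $P^+f\in\cH_\loc$, continuous in $f\in C^\infty$.
\end{lemma}

The generalized scattering data are
\[
h(\lambda,\varsigma)=(2\pi)^{-2}\langle v\psi(\lambda),e_{-\varsigma}\rangle,\qquad b(\lambda)=h(\lambda,\lambda^*),\qquad\lambda\in U,\ \varsigma\ne0 .
\]
In case (d) we put $\psi^+(\lambda)=P^+e_\lambda$ and $h^+(\lambda,\varsigma)=(2\pi)^{-2}\langle v\psi^+(\lambda),e_{-\varsigma}\rangle$. The restriction of $h^+$ to $|\lambda|=|\varsigma|=1$ is the scattering amplitude.

Inside $\Lambda$ we need a family of solutions that is holomorphic in $\lambda$. We allow either of two choices:
\[
(G^\circ,P^\circ,\gamma^\circ_\lambda)=(G^+,P^+,\gamma_\lambda)\qquad\text{or}\qquad(G^\circ,P^\circ,\gamma^\circ_\lambda)=(G_R,P_R,\gamma_\lambda-\gamma_R).
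\]
The first is that of \cite{LNV} and requires (d). The second, which freezes the spectral parameter as in \cite{LV2}, is always available. In both cases we put $\psi^\circ(\lambda)=P^\circ e_\lambda$.

\begin{lemma}\label{Lid}
Let $R$ be admissible. For $\lambda\in U$ we have $b(-\lambda^*)=b(\lambda)$ and
\begin{gather}
\bar\lambda\,\partial_{\bar\lambda}\psi(\lambda)=\pi\sgn(|\lambda|-1)\,b(\lambda)\,\psi(\lambda^*),\label{dbar}\\
\psi(\lambda)=\psi^\circ(\lambda)+\pi\int_{\gamma^\circ_\lambda}h(\lambda,\varsigma)\,\psi^\circ(\varsigma)\,\frac{d\varsigma}{\varsigma}.\label{jump}
\end{gather}
For $|\lambda|\ge R$ and compactly supported $F\in\cH^*$,
\begin{equation}\label{dG}
4\pi\,d_\lambda(\cG_\lambda F)=\psi(\lambda)\langle F,\psi(-\lambda)\rangle\frac{d\lambda}{\lambda}+\psi(\lambda^*)\langle F,\psi(-\lambda^*)\rangle\frac{d\bar\lambda}{\bar\lambda}.
\end{equation}
\end{lemma}

\section{The global Riemann--Hilbert problem}

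Since $h(\lambda,\cdot)$ is holomorphic, the values of $h$ on $\partial\Lambda\times\partial\Lambda$ determine it on $\partial\Lambda\times\overline\Lambda$.

\begin{problem}\label{RH}
Given $x\in\R^2$, $h$ on $\partial\Lambda\times\partial\Lambda$ and $b$ on $U$, find $\Psi^\circ\in C(\overline\Lambda)$ and $\Psi\in C(U)$ such that:
\begin{enumerate}
\item $\Psi^\circ$ is holomorphic in $\Lambda$, and $\Psi$ satisfies \eqref{dbar} in the interior of $U$, in the sense of distributions;
\item $\Psi$ and $\Psi^\circ$ satisfy \eqref{jump} for $\lambda\in\partial\Lambda$;
\item for some $\delta>0$,
\begin{equation}\label{norm}
\int_U|e_{-\lambda}(x)\Psi(\lambda)-1|^2\,[\lambda]^\delta\,d\sigma<\infty .
\end{equation}
\end{enumerate}
\end{problem}

Cauchy's formula turns the integral in \eqref{jump} into an integral over $\partial\Lambda$ with a logarithmic kernel. Thus, for $G^\circ=G^+$, this is problem 3.2 of \cite{LNV}, up to the normalization of $b$, with the limits at $0$ and $\infty$ taken in the mean. We do not impose a reality condition on $\Psi$.

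\begin{theorem}\label{main}
Let $v\in\cV$, $E>0$, and let $R$ be admissible. For almost every $x\in\R^2$, problem \ref{RH} has exactly one solution, namely $\Psi^\circ=\psi^\circ(x,\cdot)$, $\Psi=\psi(x,\cdot)$. The potential is recovered from it by \eqref{rec}.

If $v\in L^p$ for some $p>1$, this holds for every $x\in\R^2$. In that case \eqref{norm} may be replaced by the condition that $e_{-\lambda}(x)\Psi(\lambda)\to1$ as $\lambda\to0$ and as $\lambda\to\infty$.
\end{theorem}

The first part is proved in section \ref{s7} and the second in section \ref{s8}. For general $v\in\cV$ the eigenfunctions need not be continuous, and we define them only for almost every $x$.

\section{An integral equation for problem \ref{RH}}

Let $Y$ be the space of pairs $(w^\circ,w)$, where $w^\circ\in C(\overline\Lambda)$ is holomorphic in $\Lambda$ and $w\in C(U\cup\{0,\infty\})$, with the supremum norm. We regard such a pair as one function, again denoted by $w$, on the complement of $\partial\Lambda$. Put
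\begin{gather*}
r(\lambda)=\pi\sgn(|\lambda|-1)\,\frac{b(\lambda)}{\bar\lambda}\,e^{-2ia(\lambda)x},\qquad\lambda\in U,\\
(Kw)(\lambda)=-\pi\int_{\gamma^\circ_\lambda}e_{-\lambda}(x)e_\varsigma(x)\,h(\lambda,\varsigma)\,w^\circ(\varsigma)\,\frac{d\varsigma}{\varsigma},\qquad\lambda\in\partial\Lambda,
\end{gather*}
and, with the standard orientation of $\partial\Lambda$,
\begin{equation}\label{Tx}
(\cT_xw)(\lambda)=-\frac1\pi\int_U\frac{r(\zeta)\,w(\zeta^*)}{\zeta-\lambda}\,d\Re\zeta\,d\Im\zeta+\frac1{2\pi i}\int_{\partial\Lambda}\frac{(Kw)(\zeta)}{\zeta-\lambda}\,d\zeta .
\end{equation}

\begin{theorem}\label{fred}
Let $v\in L^p$, $p>1$, be complex-valued with compact support, and let $R$ be admissible. For every $x\in\R^2$ the operator $\cT_x$ is compact on $Y$ and $I-\cT_x$ is invertible. The solution of
\begin{equation}\label{inteq}
w=1+\cT_xw
\end{equation}
is $w^\circ=e_{-\lambda}(x)\psi^\circ(x,\lambda)$, $w=\mu(x,\lambda)$.
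\end{theorem}

For real $v$ one has $\mu(\lambda^*)=\overline{\mu(\lambda)}$. The Fredholm system of \cite{LNV} is obtained by writing $\overline{w(\zeta)}$ in place of $w(\zeta^*)$ in \eqref{Tx} and eliminating the area integral. This changes the homogeneous equation, so we treat it separately.

\begin{proposition}\label{conj}
Let $v\in L^p$, $p>1$, be real with compact support, let $G^\circ=G^+$, and let $\Omega\subset\R^2$ be bounded. For all sufficiently large $R$ and every $x\in\Omega$, equation \eqref{inteq} with $\overline{w(\zeta)}$ in place of $w(\zeta^*)$ is uniquely solvable in $Y$, and its solution is that of theorem \ref{fred}.
\end{proposition}

We do not claim proposition \ref{conj} for every admissible $R$. Equation \eqref{inteq} itself needs no such restriction. Both statements are proved in section \ref{s8}.

\section{Applications to problems \ref{p1} and \ref{p2}}

Let $D$ be a bounded Lipschitz domain. For $v\in\cV$ with $\supp v\subset D$, the \emph{Cauchy data} are the pairs $(u|_{\partial D},\partial_\nu u|_{\partial D})$, where $u$ runs over the solutions in $D$ that are of class $H^1$ up to $\partial D$ in a neighbourhood of $\partial D$. For $v\in L\log L(D)$, extended by zero, we use solutions in $H^1(D)$ and the weak normal derivative. These definitions make sense for all $E\in\C$. When the Dirichlet-to-Neumann map exists, the Cauchy data form its graph.

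\begin{theorem}\label{uniq}
Let $v_1,v_2\in\cV$ be supported in $D$, or let $v_1,v_2\in L\log L(D)$. Then $v_1=v_2$ in each of the following cases:

{\rm(a)} their Cauchy data coincide at some $E\in\C$;

{\rm(b)} at some $E>0$ both satisfy the hypothesis of lemma \ref{Ldir}{\rm(d)} (for instance, both are real), and their scattering amplitudes coincide.
\end{theorem}

By lemma \ref{Lform}(a), this covers all real potentials in $L^1+H^{-1}$ for which $-\Delta+v$ is bounded below. The next theorem shows that the lower bound is needed, and that $L\log L$ is the exact threshold among the spaces $L\log^\alpha L$.

\begin{theorem}\label{cloak}
Let $D=\{|x|<3\}$ and $D_0=\{|x|<1\}$. There is a function $v\le0$, supported in $\{1\le|x|\le2\}$, with the following properties.

{\rm(a)} $\int|v|\log^\alpha(2+|v|)\,dx<\infty$ for every $\alpha<1$.

{\rm(b)} $\int|v||u|^2dx\le(1+\varepsilon)\|\nabla u\|_2^2+C_\varepsilon\|u\|_2^2$ for all $\varepsilon>0$ and $u\in H^1$. In particular, $sv\in\cV$ for $0\le s<1$.

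{\rm(c)} For every $q\in L^\infty(D_0)$ and $f\in H^{1/2}(\partial D)$, the problem $(-\Delta+v+q)u=0$, $u|_{\partial D}=f$, has exactly one solution in $H^1(D)$. This solution does not depend on $q$.
\end{theorem}

Thus all the potentials $v+q$ have the same Dirichlet-to-Neumann map. Adding the constant $E$ on $D$ gives an example at any energy. Both theorems are proved in section \ref{s9}.

\section{Proofs of the lemmas of section \ref{s2}}\label{s6}

\subsection{Proof of lemma \ref{Lform}}

Assume only that the form is sectorial. Let $V_\varepsilon$ be a mollification of $V=\Re v+c_0$ with a nonnegative kernel. Averaging over translations shows that $-\Delta+V_\varepsilon\ge0$. By the Allegretto--Piepenbrink theorem, $\Delta\psi_\varepsilon=V_\varepsilon\psi_\varepsilon$ has a positive smooth solution in $\R^2$.

The field $A_\varepsilon=\nabla\log\psi_\varepsilon$ satisfies $V_\varepsilon=\operatorname{div}A_\varepsilon+|A_\varepsilon|^2$. Testing with $\beta^2$, where $\beta\in C_c^\infty$ is real, gives
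\[
\int|A_\varepsilon|^2\beta^2\le2\langle V_\varepsilon,\beta^2\rangle+4\int|\nabla\beta|^2 .
\]
At distance greater than $2$ from $\supp v$, the fields $A_\varepsilon$ are uniformly bounded, by Harnack's inequality and interior gradient estimates. Along a subsequence, $A_\varepsilon$ converges weakly in $L^2_\loc$ to a real field $A\in L^2+L^\infty$, and $|A_\varepsilon|^2$ converges as a measure to $|A|^2+\kappa$ with $\kappa\ge0$. Hence $V=\operatorname{div}A+|A|^2+\kappa$, and
\begin{equation}\label{ricc}
\|u\|_\cH^2=\|\nabla u-Au\|_2^2+\int|u|^2d\kappa,\qquad u\in C_c^\infty .
\end{equation}

(a) Let $u_n\in C_c^\infty$ be a Cauchy sequence for $\|\cdot\|_\cH$ with $u_n\to0$ in $L^2$. Then $\nabla u_n-Au_n$ converges in $L^2$ and tends to zero in distributions, so it tends to zero in $L^2$.

The functions $t_n=|u_n|^2/(1+|u_n|^2)$ satisfy $|\nabla t_n|\le|\nabla u_n-Au_n|+|A|$. They are therefore bounded in $H^1_\loc\cap L^\infty$, and they tend to zero in $L^2$. Locally $\kappa=V-\operatorname{div}A-|A|^2$ belongs to $L^1+H^{-1}$. Hence $\int\beta t_n\,d\kappa\to0$ for all $\beta\in C_c^\infty$, that is, $u_n\to0$ locally in $\kappa$-measure. Since $u_n$ converges in $L^2(\kappa)$, its limit there is zero. By \eqref{ricc}, $\|u_n\|_\cH\to0$.

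(b) Inequality \eqref{prod} follows from \eqref{ricc}, the product rule and density.

Write $A=A_1+A_2$ with $\|A_1\|_2$ small and $A_2$ bounded, and put $n(u)=\||\xi|^{1/2}\hat u\|_2$. We have $|\xi|^{1/2}\le T^{1/2}+|\xi|(T+|\xi|)^{-1/2}$ and $\nabla u=(\nabla u-Au)+A_2u+A_1u$. The embeddings $L^{4/3}\subset\dot H^{-1/2}$ and $\dot H^{1/2}\subset L^4$ then give, for $u\in C_c^\infty$,
\[
n(u)\le T^{1/2}\|u\|_2+CT^{-1/2}\|u\|_\cH+C_1\|A_1\|_2\,n(u),
\]
with an absolute constant $C_1$. Choose $C_1\|A_1\|_2\le1/2$. By density,
\[
n(u)\le2T^{1/2}\|u\|_2+CT^{-1/2}\|u\|_\cH,\qquad u\in\cH .
\]
If $\hat u=0$ for $|\xi|<16T$, the first term on the right is at most $n(u)/2$. This proves \eqref{high}. \qed

\subsection{Proof of lemma \ref{Lsol}}

For smooth $u$ and real $\beta\in C_c^\infty$ we have $\Re Q(\beta u,\beta\bar u)=\Re Q(u,\beta^2\bar u)+\int|\nabla\beta|^2|u|^2$. By density, a solution $u$ in a neighbourhood of $\supp\beta$ satisfies
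\begin{equation}\label{cacc}
\|\beta u\|_\cH^2=\int\big(|\nabla\beta|^2+(E+c_0)\beta^2\big)|u|^2dx .
\end{equation}
This proves (a).

For (b), let $\beta_r=\beta((\cdot-x)/r)$, where $\beta$ is supported in the unit disc and equals $1$ near $0$. By \eqref{cacc}, the functions $(\beta_1-\beta_r)u$ are bounded in $\cH$ as $r\to0$. They converge in $L^2$, so $\beta_1u\in\cH$.

For $\varphi\in C_c^\infty$, the functions $\beta_r\varphi$ are bounded in $\cH$ by \eqref{prod} and tend to zero in $L^2$. They therefore tend to zero weakly in $\cH$. The equation holds against $(1-\beta_r)\varphi$, and in the limit it holds against $\varphi$. \qed

\subsection{Proof of lemma \ref{Ldir}}

Since $a\perp\eta$ and $N^2=|\eta|^2+E$, a direct computation gives
\begin{equation}\label{symb}
\frac{|\eta|}{N}\,|\xi||\xi+2a|\le|S(\xi)|\le|\xi||\xi+2a| .
\end{equation}

\emph{Step 1: the free equation.} Let $F$ be a compactly supported distribution, and let $\beta\in C_c^\infty$ equal $1$ near its support. Then $(1-\beta)(g*F)=g*\varphi$ for some $\varphi\in C_c^\infty$. This function lies in $L^4$, because $\hat\varphi/S\in L^{4/3}$.

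Moreover, $g*F$ is the only solution of $-S(D)w=F$ that is in $L^4$ outside a compact set. Indeed, the difference of two such solutions is smooth, lies in $L^4$, and has Fourier transform supported at two points.

Consequently, $u\in\cH_\loc$ solves \eqref{LS} with $f=0$ if and only if $w=e_{-\lambda}u$ satisfies
\begin{equation}\label{conjeq}
(S(D)+v)w=-e_{-\lambda}F,\qquad w\in L^4 .
\end{equation}
This proves (b) at every non-exceptional point.

\emph{Step 2: a function space.} Let $N$ be large, and let $M\ge4$ be a constant to be fixed below. Let $X=X_k$ consist of the sums $u=u'+u''$, where $\hat u'$ is supported in $|\xi|\le MN$, where $u''\in\cH$ has $\hat u''=0$ in this disc, and where
\[
\|u\|_X^2=\int|S||\hat u'|^2d\xi+\|u''\|_\cH^2<\infty .
\]
With constants depending on $M$ but not on $k$,
\begin{equation}\label{emb}
N^{1/2}\|u\|_4+\|u'\|_\infty+N^{-1/2}\|\nabla u'\|_4\le C\|u\|_X .
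\end{equation}
For $u''$ this follows from \eqref{high}. For $u'$, split $\hat u'$ according to which of the points $0$, $-2a$ is nearer. By \eqref{symb}, $|S|$ is at least $cN$ times the distance to that point, so $\dot H^{1/2}\subset L^4$ gives the $L^4$ bounds. The $L^\infty$ bound follows from Cauchy--Schwarz, since $\int_{|\xi|\le MN}|S|^{-1}d\xi\le C$.

The function $u'$ is smooth, so $X\subset\cH_\loc\cap L^4$. The inclusion $H^s\subset\cH$ shows that $\cH\subset X$ continuously. Since the $u'$ with $\hat u'\in L^2$ are dense, $\cH$ is dense in $X$, and so is $C_c^\infty$. By step 1, a solution $w\in\cH_\loc$ of \eqref{conjeq} is the sum of an element of $\cH$ and a function $g*\varphi$. It therefore belongs to $X$.

\emph{Step 3: invertibility for large $N$.} For $u,w\in X$ define
\begin{align*}
B(u,w)={}&\int S\,\hat u'\,\overline{\hat w'}\,d\xi+\Big[Q(u'',\overline{w''})+2\int(k\xi)\,\hat u''\,\overline{\hat w''}\,d\xi\Big]\\
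&+\Big[\langle v,u'\bar w\rangle+\langle v,u''\overline{w'}\rangle\Big].
\end{align*}
For $w\in C_c^\infty$ this equals $\langle(S(D)+v)u,\bar w\rangle$.

By \eqref{high}, the first bracket is bounded on $X\times X$. For $w''=u''$ its real part is at least $(1-C/M)\|u''\|_\cH^2$, with $C$ independent of $M$ and $k$. Fix $M$ so that $C/M\le1/2$.

Let $\|u\|_X=\|w\|_X=1$. Apply \eqref{prod} to the product of $\overline{w''}$ with $u'$, and to the product of $\chi$ with $u'\overline{w'}$. Together with \eqref{emb} this gives
\[
\|\chi u'\bar w\|_\cH\le C,\qquad\|\chi u'\bar w\|_2\le C/N .
\]
Hence, for every $f\in L^2$,
\[
|\langle v,u'\bar w\rangle|\le C\|v-f\|_{\cH^*}+C\|f\|_2/N .
\]
The same bound holds for $\langle v,u''\overline{w'}\rangle$. Since $L^2$ is dense in $\cH^*$, the second bracket tends to zero in norm as $N\to\infty$.

Let $J$ be the unitary operator on $X$ that multiplies $\hat u'$ by $S/|S|$ and fixes $u''$. For large $N$ we have shown that $B$ is uniformly bounded and that $\Re B(u,Ju)\ge\frac14\|u\|_X^2$. By the Lax--Milgram theorem, \eqref{conjeq} has a unique solution, and
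\begin{equation}\label{res}
\|w\|_X\le C\|e_{-\lambda}F\|_{X^*}.
\end{equation}
Here $X^*$ denotes the antidual of $X$.

Thus large $R$ are admissible, $\cG_\lambda$ is defined, and $P_\lambda f=f+\cG_\lambda(vf)$. The bilinear transpose of $S(D)+v$ is the same operator with $-k$ in place of $k$, and $X_{-k}=\overline{X_k}$. By the density of $C_c^\infty$, the symmetry in (a) follows for large $N$.

\emph{Step 4: the remaining $\lambda$.} Fix $\lambda_1$ as in step 3. Equation \eqref{LS} is equivalent to
\[
u=\cG_{\lambda_1}F+P_{\lambda_1}\big[f+(G_\lambda-G_{\lambda_1})*(F+vu)\big].
\]
By \eqref{green}, $G_\lambda-G_{\lambda_1}$ is smooth in $x$ and real-analytic in $\lambda$. So this is an equation for $\chi u\in\cH$ with a compact operator that depends real-analytically on $\lambda$. The Fredholm alternative proves (a); the symmetry extends to $U$ by analyticity. By step 1, $\|m(\cdot,\lambda)\|_4$ is locally bounded on $U$.

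The same argument with $G^+$ in place of $G_\lambda$ gives the solvability in (d). Let $v$ be real and $u=G^+*(vu)$. Then $u$ is outgoing. Since $Q(\beta u,\beta\bar u)$ is real, its flux through large circles vanishes. By Rellich's lemma $u$ has compact support, and $u=0$ by (b).

\emph{Step 5: mean estimates.} Let $F\in\cH^*$ be supported in a fixed disc, and let $\beta\in C_c^\infty$ equal $1$ near that disc. If $\hat\varphi\in L^2$ is supported in $|\xi|\le T$, then \eqref{prod} gives $\|\beta\varphi\|_\cH\le CT\|\varphi\|_2$. By duality and dyadic summation,
\[
\int_{|\xi|\le T}|\hat F|^2d\xi\le CT^2\|F\|_{\cH^*}^2,\qquad\int_{|\xi|\le T}\frac{|\hat F|^2}{|\xi|}\,d\xi\le CT\|F\|_{\cH^*}^2 .
\]
For large $n$ we have $N\asymp2^n$ on $U_n$, and $\int_{U_n}|\xi+2a|^{-1}d\sigma\le C2^{-n}$ for all $\xi$. Therefore
\begin{equation}\label{avg}
\int_{U_n}\|F\|_{X^*}^2d\sigma\le C\|F\|_{\cH^*}^2+C\int_{U_n}\int_{|\xi|\le MN}\frac{|\hat F|^2\,d\xi}{|\xi||\xi+2a|}\,d\sigma\le C\|F\|_{\cH^*}^2 .
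\end{equation}
Since $(S(D)+v)m=-v$, \eqref{res} and \eqref{avg} give $\int_{U_n}\|m\|_X^2d\sigma\le C$. With \eqref{emb} this proves \eqref{mean}.

Finally, $(\Delta+2ik\cdot\nabla)\mu=v+vm$. For $\varphi\in C_c^\infty$ and $f\in L^2$, apply \eqref{avg} to the conjugate of $\varphi(v-f)$. This gives
\[
\int_{U_n}|\langle vm,\varphi\rangle|\,d\sigma\le C_\varphi\big(\|v-f\|_{\cH^*}+2^{-n/2}\|f\|_2\big).
\]
Let $n\to\infty$, and then let $f\to v$ in $\cH^*$. Since $\sigma(U_n)$ is constant for large $n$, we obtain \eqref{rec}. \qed

\subsection{Proof of lemma \ref{Lid}}

Note that $P_\lambda=P_{\lambda^*}$, $\cG_\lambda=\cG_{\lambda^*}$ and $e_\varsigma*F=e_\varsigma\langle F,e_{-\varsigma}\rangle$. Formula \eqref{jump} follows from \eqref{green} and the identity
\[
\psi(\lambda)=P^\circ\big[e_\lambda+(G_\lambda-G^\circ)*(v\psi(\lambda))\big].
\]
Differentiation of \eqref{green} and \eqref{LS} gives
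\[
4\pi\,dG_\lambda=\sgn(|\lambda|-1)\Big(e_\lambda\frac{d\lambda}\lambda+e_{\lambda^*}\frac{d\bar\lambda}{\bar\lambda}\Big),\qquad du=P_\lambda\big[df+dG_\lambda*(F+vu)\big].
\]
Taking $f=e_\lambda$ and $F=0$, we obtain \eqref{dbar}. The symmetry of $\cG_\lambda$ gives, for smooth $f$,
\[
\langle F+v\cG_\lambda F,f\rangle=\langle F,P_{-\lambda}f\rangle .
\]
With $f=e_{-\lambda}$ and $f=e_{-\lambda^*}$ this yields \eqref{dG}. With $F=ve_\lambda$ and $f=e_{-\lambda^*}$ it yields $b(\lambda)=b(-\lambda^*)$. \qed

\section{Proof of the first part of theorem \ref{main}}\label{s7}

\subsection{An exact differential form}

Let $\Psi^\circ,\Psi$ satisfy items 1 and 2 of problem \ref{RH}. For $|\lambda|\ge R$ consider the following form, whose coefficients are solutions of \eqref{schr} in a variable $y\in\R^2$:
\[
\omega=\Psi(\lambda)\,\psi(y,-\lambda)\,\frac{d\lambda}{\lambda}+\Psi(\lambda^*)\,\psi(y,-\lambda^*)\,\frac{d\bar\lambda}{\bar\lambda}.
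\]

\begin{lemma}\label{Lexact}
{\rm(a)} The form $\omega$ is exact in $|\lambda|>R$.

{\rm(b)} If $\Psi=0$ on $\partial\Lambda$, then $\Psi^\circ=0$.
\end{lemma}

\begin{proof}
We first show that linear relations pass from $\psi,\psi^\circ$ to $\Psi,\Psi^\circ$. If $\tau$ and $\tau^\circ$ are finite measures on $\partial\Lambda$, then
\begin{equation}\label{transfer}
\int\psi\,d\tau=\int\psi^\circ d\tau^\circ\ \text{ in }\cH_\loc\quad\Longrightarrow\quad\int\Psi\,d\tau=\int\Psi^\circ d\tau^\circ .
\end{equation}
Substitute \eqref{jump} on both sides of the implication. The differences of the two integrals become $\int\psi^\circ d\tau_1$ and $\int\Psi^\circ d\tau_1$, with the same finite measure $\tau_1$ on $\overline\Lambda$. Since $P^\circ$ is injective, the hypothesis says that $\int e_\varsigma(y)\,d\tau_1(\varsigma)=0$ for all $y$. Differentiating in $y$ at $0$, we find that $\tau_1$ annihilates all integer powers of $\varsigma$. As $\Psi^\circ$ is a uniform limit of Laurent polynomials on $\overline\Lambda$, \eqref{transfer} follows.

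(a) For $|\lambda|>R$, equation \eqref{dbar} at $\lambda$ and at $\lambda^*$ reads
\[
\bar\lambda\partial_{\bar\lambda}[\Psi(\lambda)]=\pi b(\lambda)\Psi(\lambda^*),\qquad\lambda\partial_\lambda[\Psi(\lambda^*)]=\pi b(\lambda^*)\Psi(\lambda).
\]
Since $b(-\lambda)=b(\lambda^*)$ and $b(-\lambda^*)=b(\lambda)$, we also have
\[
\bar\lambda\partial_{\bar\lambda}[\psi(-\lambda)]=\pi b(\lambda^*)\psi(-\lambda^*),\qquad\lambda\partial_\lambda[\psi(-\lambda^*)]=\pi b(\lambda)\psi(-\lambda).
\]
Hence $\bar\lambda\partial_{\bar\lambda}[\Psi(\lambda)\psi(-\lambda)]=\lambda\partial_\lambda[\Psi(\lambda^*)\psi(-\lambda^*)]$, and $\omega$ is closed.

For $F\in C_c^\infty$ the function $\cG_\lambda F$ is single-valued on $|\lambda|=R$. So the integral of the right side of \eqref{dG} over this circle is zero. This is a relation $\int\psi\,d\tau=0$, and \eqref{transfer} turns it into $\langle F,\oint_{|\lambda|=R}\omega\rangle=0$. Thus the period of $\omega$ vanishes.

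(b) For $\lambda\in\partial\Lambda$ we have $P_Re_\lambda=\psi(\lambda)+(\cG_R-\cG_\lambda)(ve_\lambda)$. Integrate \eqref{dG} along the outer circle from $\lambda$ or $\lambda^*$ to $R$. This gives $P_Re_\lambda=\int\psi\,d\tau_\lambda$, with uniformly bounded measures $\tau_\lambda$ on $\partial\Lambda$.

Next, $\psi^\circ(\lambda)=P_R[e_\lambda+(G^\circ-G_R)*(v\psi^\circ(\lambda))]$. By \eqref{green}, the bracket is the integral of $e_\varsigma$ against a finite measure on $\overline\Lambda$. Since $e_\varsigma$ is holomorphic in $\varsigma$, the Poisson formula allows us to move this measure to $\partial\Lambda$. Therefore $\psi^\circ(\lambda)=\int\psi\,d\tau$ for some finite measure $\tau$ on $\partial\Lambda$. By \eqref{transfer}, $\Psi^\circ=0$ on $\partial\Lambda$, and hence in $\Lambda$.
\end{proof}

\subsection{The vanishing lemma}

Put $m^\#(x,\lambda)=\sup_{0<r\le1}r^{-1}\|m(\cdot,\lambda)\|_{L^2(B(x,r))}$. We call $x$ \emph{regular} if $\int_Um^\#(x,\lambda)^2d\sigma<\infty$.

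\begin{lemma}\label{Lvan}
Let $x$ be regular, and let $\Psi^\circ,\Psi$ satisfy items 1 and 2 of problem \ref{RH}. Suppose that $w(\lambda)=e_{-\lambda}(x)\Psi(\lambda)$ satisfies $\int_U|w|^2[\lambda]^\delta d\sigma<\infty$ for some $\delta>0$. Then $\Psi=0$ and $\Psi^\circ=0$.
\end{lemma}

\begin{proof}
The map $\lambda\mapsto\eta$ is a bi-Lipschitz diffeomorphism of $\{|\lambda|>R\}$ onto $\{|\eta|>\rho\}$, where $\rho=\frac{\sqrt E}2(R-R^{-1})$. We use $\eta$ as the coordinate. By lemma \ref{Lexact}, $\omega=d\cF$, where each $\cF(\eta)$ is a solution of \eqref{schr} in $y\in\R^2$. Since $|e_\lambda(x)e_{-\lambda}(y)|=e^{\eta(y-x)}$,
\begin{equation}\label{gradF}
|\nabla_\eta\cF(\eta,y)|\le\frac{C}{|\eta|}\,e^{\eta(y-x)}\sum_{\zeta\in\{\lambda,\lambda^*\}}|w(\zeta)|\big(1+|m(y,-\zeta)|\big).
\end{equation}
Put
\[
\Theta(\eta)=\sum_{\zeta\in\{\lambda,\lambda^*\}}|w(\zeta)|\big(1+\|m(\cdot,-\zeta)\|_4+m^\#(x,-\zeta)\big).
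\]
By Cauchy--Schwarz, \eqref{mean} and the hypotheses,
\begin{equation}\label{Theta}
\int_{|\eta|>\rho}\Theta(\eta)\,|\eta|^{-2}d\eta<\infty .
\end{equation}

\emph{Step 1: good rays.} Call a ray $\eta_0+t\theta$, $t\ge0$, $|\theta|=1$, \emph{good} if it lies in $\{|\eta|>\rho\}$ and
\[
\int_0^\infty\Theta(\eta_0+t\theta)\,\frac{dt}{1+t}<\infty .
\]
By \eqref{Theta} and Fubini's theorem, for almost every $\eta_0$ the function $\Theta(\eta)|\eta-\eta_0|^{-1}(1+|\eta-\eta_0|)^{-1}$ is integrable. For such $\eta_0$, almost every ray from $\eta_0$ that misses the disc $|\eta|\le\rho$ is good. The directions of the rays missing the disc fill an open arc longer than $\pi$. Hence there are three good rays from $\eta_0$ whose directions $\theta_1,\theta_2,\theta_3$ have $0$ in the interior of their convex hull. For some $c>0$, the cones
\[
\Gamma_j=\{y:\theta_j(y-x)<-c|y-x|\}
\]
then cover $\R^2\setminus\{x\}$.

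\emph{Step 2: the limit of $\cF$.} By \eqref{gradF}, along a good ray $\cF$ converges in $L^2_\loc(\Pi_\theta)$, where $\Pi_\theta=\{y:\theta(y-x)<0\}$. We claim that two good rays, with directions $\theta$ and $\theta'$, give the same limit on $\Pi_\theta\cap\Pi_{\theta'}$.

Let $\theta\ne\pm\theta'$, and join the rays by the segments
\[
\eta(s,t)=(1-s)(\eta_0+t\theta)+s(\eta_0'+t\theta'),\qquad0\le s\le1 .
\]
For large $t$, the length of the segment, $|\eta(s,t)|$ and the Jacobian of $(s,t)\mapsto\eta$ are all comparable to $t$. For $y$ in a compact subset $Z$ of $\Pi_\theta\cap\Pi_{\theta'}$, the exponential in \eqref{gradF} is bounded on these segments. Thus
\[
\|\cF(\eta_0+t\theta)-\cF(\eta_0'+t\theta')\|_{L^2(Z)}\le C\int_0^1\Theta(\eta(s,t))\,ds .
\]
By \eqref{Theta}, the right side is integrable at infinity against $dt/t$. It therefore tends to zero along a sequence, which proves the claim in this case. If $\theta=\theta'$, compare both rays with a third one of nearby direction. If $\theta=-\theta'$, the half-planes are disjoint.

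The limits thus define one function $\cF_\infty$ on $\R^2\setminus\{x\}$. By lemma \ref{Lsol}(a) it is a solution there.

\emph{Step 3: $\cF$ is constant.} Take $\eta_0=\eta(\lambda_0)$ as in step 1, and put $H=\cF_\infty-\cF(\eta_0)$. Integrating \eqref{gradF} along the $j$th ray gives, for $y\in\Gamma_j$,
\begin{equation}\label{Hest}
e^{-\eta_0(y-x)}|H(y)|\le C\int_0^\infty e^{-ct|y-x|}\sum_\zeta|w(\zeta)|\big(1+|m(y,-\zeta)|\big)\frac{dt}{1+t}.
\end{equation}
By Minkowski's inequality and the definition of $m^\#$, for $0<r\le1$,
\[
\|H\|_{L^2(B(x,r))}\le Cr\sum_j\int_0^\infty\Theta(\eta_0+t\theta_j)\frac{dt}{1+t}\le C'r .
\]
By lemma \ref{Lsol}(b), $H$ is a solution in the whole plane.

The $L^4$ norm of the right side of \eqref{Hest} is at most
\[
C\int_0^\infty\Big(t^{-1/2}\sum_\zeta|w(\zeta)|+\Theta(\eta_0+t\theta_j)\Big)\frac{dt}{1+t}.
\]
This is finite, because $w$ is continuous and the ray is good. Since $|e_{\lambda_0}(y)|=e^{-\eta_0y}$, we have $e_{\lambda_0}H\in L^4$. Lemma \ref{Ldir}(b), applied at $-\lambda_0$, gives $H=0$.

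So $\cF(\eta_0)=\cF_\infty$ for almost every $\eta_0$, and by continuity $\cF$ is constant. Hence $\omega=0$. No $\psi(\cdot,\lambda)$ vanishes identically, so $\Psi=0$ on $U$. By lemma \ref{Lexact}(b), $\Psi^\circ=0$.
\end{proof}

\subsection{End of the proof}

The functions $\psi$ and $\psi^\circ$ are smooth in $\lambda$ with values in $L^2_\loc$. By Fubini's theorem and the Sobolev embedding in $\lambda$, they have versions that are smooth in $\lambda$ for almost every $x$. By lemma \ref{Lid}, these satisfy items 1 and 2 of problem \ref{RH} for almost every $x$.

The Hardy--Littlewood maximal theorem, applied to $|m|^2$, gives $\|m^\#(\cdot,\lambda)\|_4\le C\|m(\cdot,\lambda)\|_4$. So \eqref{mean} implies
\[
\int_U\big(|m(x,\lambda)|^2+m^\#(x,\lambda)^2\big)[\lambda]^{1/2}d\sigma<\infty\quad\text{for almost every }x .
\]
At such points $x$ is regular and \eqref{norm} holds. The difference of two solutions of problem \ref{RH} vanishes by lemma \ref{Lvan}. \qed

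\section{Proofs for potentials in $L^p$}\label{s8}

\subsection{Proof of theorem \ref{fred} and of the second part of theorem \ref{main}}

We may assume that $1<p<2$. Now $\cH=H^1$. By elliptic regularity, $\psi$ and $\psi^\circ$ are smooth in $\lambda$ with values in $C(\R^2)$. By \eqref{symb} and the Hausdorff--Young inequality,
\[
\|g*f\|_\infty\le C\|S^{-1}\|_p\|\hat f\|_{p'}\le CN^{-2/p'}\|f\|_p .
\]
Since $m=g*(v+vm)$, it follows that
\begin{equation}\label{sup}
\|m(\cdot,\lambda)\|_\infty\le C[\lambda]^{-2/p'},\qquad\lambda\in U .
\end{equation}
Hence every $x$ is regular, and $\psi^\circ(x,\cdot)$, $\psi(x,\cdot)$ solve problem \ref{RH}. By lemma \ref{Lvan} this is the only solution.

\emph{Compactness.} We have $b(\lambda)=(2\pi)^{-2}\int e^{2iay}v\mu\,dy$. So $|b|\le C|\hat v(-2a)|+C[\lambda]^{-2/p'}$, and $\hat v\in L^{p'}$ gives $\|b\|_{L^{p'}(U_n,d\sigma)}\le C2^{-2n/p'}$. Choose $q$ with $2<q\le p'$ and $\alpha:=1-2/q<2/p'$. Then
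\[
\int_U|b|^q[\lambda]^{q-2}d\sigma<\infty .
\]
Extend $r$ by zero to $\Lambda$. The last bound says that $r$ belongs to Vekua's space $L_{q,2}$: both $r(\lambda)$ and $|\lambda|^{-2}r(1/\lambda)$ are in $L^q$ on the unit disc. The Cauchy transform maps $L_{q,2}$ boundedly to the bounded, $\alpha$-H\"older functions on $\C$ that are $O(|\lambda|^{-\alpha})$ at infinity \cite[chapter 1, \S6]{V}. So the first term of \eqref{Tx} is compact on $Y$.

Let $\lambda,\lambda'$ be nearby points of $\partial\Lambda$. The chain $\gamma^\circ_\lambda-\gamma^\circ_{\lambda'}$ is homologous in $\overline\Lambda$ to two arcs of length $O(|\lambda-\lambda'|)$. Hence $K$ maps $Y$ boundedly to the Lipschitz functions on $\partial\Lambda$. By the Plemelj--Privalov theorem, the second term of \eqref{Tx} is H\"older continuous up to $\partial\Lambda$ from each side. It is therefore compact on $Y$ as well.

\emph{Equivalence.} Let $w\in Y$ and $c\in\C$. By the jump formula for the Cauchy integral and Liouville's theorem, $w=c+\cT_xw$ holds if and only if $w(\infty)=c$ and the pair $e_\lambda(x)(w^\circ,w)$ satisfies items 1 and 2 of problem \ref{RH}. In particular, by \eqref{sup}, the functions named in theorem \ref{fred} solve \eqref{inteq}.

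\emph{Injectivity.} Let $w=\cT_xw$. Then $w=O(|\lambda|^{-\alpha})$ at infinity, and $w-w(0)=O(|\lambda|^\alpha)$ at zero. By lemma \ref{Lexact}(a), the integral of $\omega$ over $|\lambda|=t$ vanishes for every $y$. At $y=x$ this reads
\[
\oint_{|\lambda|=t}\Big(w(\lambda)\mu(x,-\lambda)\frac{d\lambda}\lambda+w(\lambda^*)\mu(x,-\lambda^*)\frac{d\bar\lambda}{\bar\lambda}\Big)=0 .
\]
Letting $t\to\infty$ and using \eqref{sup}, we get $w(0)=w(\infty)=0$. So $w=O([\lambda]^{-\alpha})$, and lemma \ref{Lvan} gives $w=0$. By the Fredholm alternative, $I-\cT_x$ is invertible.

Finally, a solution of items 1 and 2 with $e_{-\lambda}(x)\Psi\to1$ at $0$ and $\infty$ gives an element of $Y$ that solves \eqref{inteq}. It is therefore unique. \qed

\subsection{Proof of proposition \ref{conj}}

Fix an admissible $R_0$. In this proof $\cT_x$ and $Y$ refer to $R_0$. The operator $\cT_x$ is norm-continuous in $x$, so $(I-\cT_x)^{-1}$ is bounded uniformly for $x\in\Omega$.

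Let $R>R_0$, and let $(w^\circ,w)$ solve the homogeneous modified equation for the radius $R$. Put $\Psi^\circ=e_\lambda(x)w^\circ$, and put $\Psi=e_\lambda(x)w$ for $[\lambda]\ge R$. Extend $\Psi$ to $R_0\le[\lambda]\le R$ by formula \eqref{jump}. The extension is continuous across $[\lambda]=R$.

By \eqref{dbar}, $\bar\lambda\partial_{\bar\lambda}h(\lambda,\varsigma)=\pi\sgn(|\lambda|-1)b(\lambda)h(\lambda^*,\varsigma)$. Differentiating \eqref{jump}, including the endpoint $\lambda^*$ of $\gamma_\lambda$, we find that $\Psi$ satisfies \eqref{dbar} for $R_0<[\lambda]<R$.

We thus obtain an element $\tilde w\in Y$ such that $(I-\cT_x)\tilde w$ is the Cauchy transform of a function that vanishes for $[\lambda]<R$ and is bounded by $2|r|\,\|\tilde w\|_Y$. The $L_{q,2}$ norm of the restriction of $r$ to $[\lambda]\ge R$ is independent of $x$ and tends to zero as $R\to\infty$. Hence $\tilde w=0$ for large $R$. Then $w=0$, and $w^\circ=0$ by analytic continuation.

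The modified operator is compact and real-linear, so the Fredholm alternative gives unique solvability. Since $v$ and $G_\lambda$ are real and $\overline{e_\lambda}=e_{\lambda^*}$, we have $\overline{\mu(\lambda)}=\mu(\lambda^*)$. So the solution of \eqref{inteq} also solves the modified equation. \qed

\section{Proofs of theorems \ref{uniq} and \ref{cloak}}\label{s9}

\subsection{Proof of theorem \ref{uniq}}

In case (a), adding $1-E$ to both potentials on $D$ reduces the problem to $E=1$. Choose $R$ admissible for both potentials. It suffices to prove that $h_1=h_2$. Indeed, theorem \ref{main} with $G^\circ=G_R$ then gives $\psi_1=\psi_2$ almost everywhere, and \eqref{rec} gives $v_1=v_2$. Fix $\lambda\in U$.

(a) In $D$, replace $\psi_1(\lambda)$ by a solution for $v_2$ with the same Cauchy data. The result is a solution for $v_2$ in the plane. By lemma \ref{Ldir}(b) it equals $\psi_2(\lambda)$. Hence $\psi_1-\psi_2$ has compact support, and
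\[
\langle v_1\psi_1-v_2\psi_2,e_{-\varsigma}\rangle=\langle(\Delta+E)(\psi_1-\psi_2),e_{-\varsigma}\rangle=0 .
\]

(b) The functions $h_j^+$ are holomorphic on $(\C\setminus0)^2$, so they coincide everywhere. Let
\[
u_0=e_\lambda+(G_\lambda-G^+)*(v_1\psi_1(\lambda)),
\]
so that $P_1^+u_0=\psi_1(\lambda)$, and put $u=P_2^+u_0$. By \eqref{green}, $u_0$ is a superposition of the functions $e_\varsigma$. Hence $h_1^+=h_2^+$ implies
\[
\langle v_2u,e_{-\varsigma}\rangle=\langle v_1\psi_1(\lambda),e_{-\varsigma}\rangle\quad\text{for all }\varsigma .
\]
By \eqref{green} again, $(G_\lambda-G^+)*(v_2u)=u_0-e_\lambda$. Thus $u=e_\lambda+G_\lambda*(v_2u)$, that is, $u=\psi_2(\lambda)$. The displayed identity now says that $h_1=h_2$. \qed

\subsection{Proof of theorem \ref{cloak}}

\emph{The potential.} For $n\ge1$ put $t_n=1+1/n$, $d_n=t_n-t_{n+1}$ and $\ell_n=e^{\sqrt n}$. On the middle circle of the annulus $\mathcal A_n=\{t_{n+1}<|x|<t_n\}$ place $n(n+1)$ equally spaced points $x_j$. Below, $n$ always denotes the number of the annulus that contains $x_j$.

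Let $B_j=B(x_j,r_j)$ with $r_j=d_n/10$; the doubled discs $2B_j$ are disjoint. Put $\varepsilon_j=r_je^{-2\pi\ell_n}$. With $s=|x-x_j|$, define
\[
\varphi_j=\begin{cases}\ell_n+\frac1{4\pi}(1-s^2/\varepsilon_j^2),&s\le\varepsilon_j,\\ \frac1{2\pi}\log(r_j/s),&\varepsilon_j\le s\le r_j,\\0,&s\ge r_j,\end{cases}\qquad v_j=-\frac{\mathbf 1_{\{s<\varepsilon_j\}}}{\pi\varepsilon_j^2\varphi_j},\qquad v=\sum_jv_j .
\]
Let $Q$ be the form of $v$ on $D$, and let $M_ju$ be the mean of $u$ over $\partial B_j$. Then $-\Delta\varphi_j+v\varphi_j=0$ in $B_j$, and
\begin{equation}\label{well}
Q(\varphi_j,u)=-M_ju,\qquad\|\nabla\varphi_j\|_2^2\le\ell_n+1,\qquad\|v_j\|_1\le1/\ell_n .
\end{equation}
Also $\log(2+|v_j|)\le C\ell_n$. For $0\le\alpha<1$ the integral in (a) is thus at most $C\sum n^2\ell_n^{\alpha-1}<\infty$, which proves (a).

\emph{Proof of (b).} On $B_j$ write $u=u^{\rm rad}+u^\perp$, where $u^{\rm rad}$ is the mean over circles centred at $x_j$. The two parts are orthogonal for both terms of $Q$. Poincar\'e's inequality on circles gives
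\begin{equation}\label{perp}
\int|v_j||u^\perp|^2\le\frac1{\pi\ell_n}\int_{B_j}|\nabla u^\perp|^2\le\frac12\int_{B_j}|\nabla u^\perp|^2 .
\end{equation}
Since $\varphi_j$ is a positive solution in $B_j$, the form $Q$ is nonnegative on $H^1_0(B_j)$. This applies to $u^{\rm rad}-M_ju$. Hence $\int|v_j||u-M_ju|^2\le\int_{B_j}|\nabla u|^2$, and
\[
\int|v_j||u|^2\le(1+\varepsilon)\int_{B_j}|\nabla u|^2+\frac{1+1/\varepsilon}{\ell_n}|M_ju|^2 .
\]
By the trace inequality, $|M_ju|^2\le C\int_{B_j}(|\nabla u|^2+r_j^{-2}|u|^2)$. Now $\ell_n^{-1}\to0$, the numbers $\ell_n^{-1}r_j^{-2}$ are bounded, and each $v_j$ is bounded. Summing over $j$ proves (b).

\emph{An auxiliary problem.} Let $\mathcal Z$ be the space of $u\in H^1(D)$ that vanish in $D_0$ and have $u^{\rm rad}=0$ on every $B_j$. By \eqref{perp}, $Q(u,\bar u)\ge\frac12\|\nabla u\|_2^2$ on $\mathcal Z$. So there is $u_0\in\mathcal Z$ with trace $f$ such that $Q(u_0,\cdot)=0$ on $\mathcal Z\cap H^1_0(D)$.

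Put $\mathcal E_n=\int_{|x|<t_n}|\nabla u_0|^2$. Let $\beta_n$ be the radial Lipschitz function that equals $1$ for $|x|\le t_n-d_n/5$, vanishes for $|x|\ge t_n$, and is linear in $|x|$ in between. It is constant on every $B_j$, so $\beta_n\bar u_0\in\mathcal Z\cap H_0^1(D)$.

The annulus $\mathcal A_n$ is a union of uniformly regular cells of size $d_n$. Each cell contains a disc $B_j$, on which $u_0$ has mean zero. Hence $\|u_0\|_{L^2(\mathcal A_n)}\le Cd_n\|\nabla u_0\|_{L^2(\mathcal A_n)}$. Testing with $\beta_n\bar u_0$ gives
\[
\tfrac12\mathcal E_{n+1}\le\int|u_0||\nabla u_0||\nabla\beta_n|\le C(\mathcal E_n-\mathcal E_{n+1}).
\]
Therefore $\mathcal E_n\le C\vartheta^n$ for some $\vartheta<1$.

\emph{Existence.} Let $\chi_j$ be radial about $x_j$, equal to $1$ on $B_j$ and supported in $2B_j$, with $\|\nabla\chi_j\|_2\le C$. Put $c_j=Q(u_0,\chi_j)=\int\nabla u_0\cdot\nabla\chi_j$, so that $|c_j|^2\le C\vartheta^n$.

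Let $\varphi$ be Lipschitz with compact support in $D\setminus\overline{D_0}$. Then
\[
\varphi-\sum_j\big[(M_j\varphi)\chi_j+(\varphi^{\rm rad}-M_j\varphi)\mathbf 1_{B_j}\big]\in\mathcal Z\cap H^1_0(D),
\]
and the sum is finite. The second term in each bracket is $Q$-orthogonal to $u_0$. Hence $Q(u_0,\varphi)=\sum c_jM_j\varphi$. By \eqref{well}, the function
\[
u=u_0+\sum_jc_j\varphi_j
\]
satisfies $Q(u,\varphi)=0$. The series converges in $H^1_0(D)$, because $\sum n^2\ell_n\vartheta^n<\infty$. Moreover, $\|\nabla u\|_{L^2(|x|<t_n)}$ decays exponentially in $n$.

For arbitrary $\varphi\in C_c^\infty(D)$ we thus have
\[
|Q(u,\varphi)|=|Q(u,\beta_n\varphi)|\le Cn^2\|\nabla u\|_{L^2(|x|<t_n)}+C\int_{1<|x|<t_n}|vu|\to0,
\]
since $vu\in L^1$ by (a) and (b). So $(-\Delta+v)u=0$ in $D$. As $u=0$ in $D_0$, it solves the problem in (c) for every $q$.

\emph{Uniqueness.} Let $\tilde u\in H^1_0(D)$ solve the problem with $f=0$. Green's formula, applied to $\tilde u$ and the solutions just constructed, gives $\langle\partial_\nu\tilde u,f\rangle=0$ for all $f$. So the extension of $\tilde u$ by zero is a solution in the plane. The potential is locally bounded in $\{|x|>1\}$, so $\tilde u=0$ there by unique continuation. Then $\tilde u$ is a compactly supported solution of $(-\Delta+q)\tilde u=0$, and it vanishes for the same reason. \qed

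\end{document}
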